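\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[linesnumbered,ruled]{algorithm2e}

\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\Ball}{\mathbb{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\err}{\operatorname{err}}

\begin{document}
\pagestyle{plain}

\title{Multidimensional Fourier Interpolation Without a Frequency Gap: Nearly Optimal Algorithms on Boxes and Balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the recovery of a sum of $k$ exponentials in $d\geq 2$ variables from noisy samples taken in a bounded window. The frequencies are off the grid and may be arbitrarily close together, and the noise is an arbitrary square integrable function. We show that the complexity of this problem depends on the shape of the window. On a box of any fixed dimension, $\widetilde{\mathcal O}(k)$ samples and operations suffice to produce a sum of $\widetilde{\mathcal O}(k)$ exponentials whose error is at most $1+\varepsilon$ times the noise, plus a negligible term. This holds for damped exponentials as well. On a Euclidean ball of fixed dimension $d\geq 3$, the sample complexity is $\widetilde\Theta(k^{d-1})$, and at any fixed relative precision so is the running time. Both algorithms use shifted Gaussian filters to convert an on-grid Sparse Fourier Transform (SFT) into an off-grid one. This is the conversion method of Merhi, Zhang, Iwen, and Christlieb with time and frequency interchanged.
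\end{abstract}

\maketitle
\thispagestyle{empty}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
\label{sec:intro}

This paper is about reconstructing an exponential sum
\begin{equation}
f(t)=\sum_{j=1}^{k}c_j e^{\lambda_j\cdot t},\qquad c_j\in\C,\quad \lambda_j\in\C^d,\quad |\lambda_j|\leq F,
\label{equ:Sum}
\end{equation}
on a bounded window $\Omega\subset\R^d$. We write $\cE_k(F)$ for the set of all such sums. The subset with every $\lambda_j\in i\R^d$ consists of the $k$-Fourier-sparse signals and is denoted by $\cT_k(F)$. An algorithm may evaluate $u=f+\eta$ at points of $\Omega$ of its choosing, where $\eta\in L^2(\Omega)$ is a fixed but arbitrary noise function. It must return a function $y$ with
\begin{equation}
\|y-f\|_\Omega\leq\Gamma\,\|\eta\|_\Omega+\delta\,\|f\|_\Omega ,
\label{equ:Goal}
\end{equation}
where $\|\cdot\|_\Omega$ is the norm of $L^2(\Omega)$. This task is known as \emph{Fourier interpolation}.

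When the frequencies lie on a grid matched to the window, SFT algorithms solve the problem in time nearly linear in $k$ in any fixed dimension \cite{GMS,HIKP,Ka}. The same is true when the frequencies are off the grid but well separated \cite{PS,JLS}. Without a gap the individual frequencies cannot be stably recovered \cite{Mo}, and the coefficients $c_j$ can be arbitrarily large compared with $\|f\|_\Omega$.

Chen, Kane, Price, and Song \cite{CKPS} showed that for $d=1$ one can nevertheless achieve \eqref{equ:Goal} in time polynomial in $k$. Their sample complexity was reduced to $\widetilde{\mathcal O}(k^4)$ in \cite{CP,SSWZ}.\footnote{A tilde hides factors polylogarithmic in $k$, $F$, $1/\delta$, and the inverse failure probability, with $d$ and $\varepsilon$ fixed.} Cai, Chen, Shao, and Wang \cite{CCSW} recently reached $\widetilde{\mathcal O}(k^2)$ samples in exponential time, and asked whether $\widetilde{\mathcal O}(k)$ samples are enough. Zhang \cite{Zh}, building on their work, obtained $\widetilde{\mathcal O}(k^3)$ samples in polynomial time. He also reports a subsequent algorithm of Cai, Chen, and Shao with $\widetilde{\mathcal O}(k^2)$ samples and $\widetilde{\mathcal O}(k^5)$ time. On a shortened interval, interpolants with $\widetilde{\mathcal O}(k)$ terms were constructed by Li, Liu, and Moitra \cite{LLM}.

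All of these gap-free results are one dimensional. For $d\geq2$, multivariate Prony methods \cite{KPRO} recover $f$ from exact data, while the guarantees of the noise robust methods \cite{HK,JLS,KKLZ} depend on the smallest distance between frequencies. We know of no earlier algorithm which achieves \eqref{equ:Goal} for $d\geq 2$ and arbitrary frequencies in time polynomial in $k$ and $\log F$. The usual reductions to one variable are of limited help. Frequencies found along different lines cannot be matched when they cannot be identified, and treating the coordinates separately leads to a product space of dimension at least $k^d$.

Here we determine the complexity of the multidimensional problem, up to logarithmic factors, on boxes and on balls of dimension at least three. Our starting point is an idea of Merhi, Zhang, Iwen, and Christlieb \cite{MZIC}. They convolve a signal with a Gaussian, so that each off-grid \emph{sample} becomes a short combination of on-grid samples. They then cover the frequency band with a few shifted copies of this filter, run a given SFT once per copy, and undo the filter. We instead multiply the signal by a Gaussian, so that off-grid \emph{frequencies} become short combinations of on-grid frequencies, and we cover the observation window with shifted and dilated copies of it.

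The difficulty is that this cannot be justified one term of \eqref{equ:Sum} at a time, because the $c_j$ are not controlled by $\|f\|_\Omega$. We use a rank argument in its place. For the ball we need a second argument, which shows that the filtered signal becomes more compressible as the filter approaches the boundary.

\subsection{Theoretical Results}

Throughout, $F\geq1$ and $\varepsilon,\delta,p\in(0,\frac12]$. Running times count exact arithmetic operations, comparisons, roundings, uniform random draws, and evaluations of elementary functions and of the error function. Our algorithms are nonadaptive, meaning that their sample points do not depend on $u$.

\begin{thm}
\label{thm:Box}
Let $d\geq2$, $\Omega=[0,1]^d$, and $L:=\ln\frac{dkF}{\varepsilon\delta p}$. There is a randomized algorithm which, for every $f\in\cE_k(F)$ and $\eta\in L^2(\Omega)$, returns a sum $y$ of $k\varepsilon^{-2}(dL)^{\mathcal O(d)}$ exponentials such that
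\[
\|y-f\|_\Omega\leq(1+\varepsilon)\|\eta\|_\Omega+\delta\|f\|_\Omega
\]
with probability at least $1-p$. It uses $k\varepsilon^{-4}(dL)^{\mathcal O(d)}$ samples and operations.
\end{thm}

\begin{thm}
\label{thm:Ball}
Fix $d\geq2$, let $\Omega$ be the Euclidean unit ball, and put $L:=\ln\frac{dkF}{\delta p}$. Let $\kappa:=d-1$ if $d\geq3$, and $\kappa:=\frac32$ if $d=2$. For every $f\in\cT_k(F)$ and $\eta\in L^2(\Omega)$, one can achieve \eqref{equ:Goal} with $\Gamma=\mathcal O_d(1)$ and probability at least $1-p$ in each of the following ways.
\begin{enumerate}
\item[(i)] With $\mathcal O_d\big(k^{\kappa}\,\delta^{-\max\{2,d-1\}}L^{\mathcal O(d)}\big)$ samples and operations. Here $y$ is a piecewise exponential sum.
\item[(ii)] With $\mathcal O_d\big(k^{\kappa}L^{\mathcal O(d)}\big)$ samples and no bound on the computation. Here $y\in\cT_k(F)$.
\end{enumerate}
\end{thm}

The next theorem shows that the difference between the two windows is inherent in the problem.

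\begin{thm}
\label{thm:Lower}
Let $\Gamma\geq1$ and $\delta\leq\frac12$. Suppose that a possibly adaptive randomized algorithm takes at most $q$ samples, and achieves \eqref{equ:Goal} with probability at least $\frac23$ for every $\eta$ and every $f$ in the class named below. There are $c,k_0>0$ depending only on $d$ and $\Gamma$, and $C_\Gamma$ depending only on $\Gamma$, such that the following hold.
\begin{enumerate}
\item[(i)] For $\cT_k(1)$ on the unit ball, $q\geq c\,k^{d-1}$ whenever $k\geq k_0$.
\item[(ii)] On $[0,1]^d$, with $k\geq k_0$ and $F\geq k^2$, one has $q\geq c\,k$ for $\cT_k(F)$ and $q\geq c\,k\ln^dF$ for $\cE_k(F)$.
\item[(iii)] For $\cT_k(1)$ on $[0,1]^d$, $q\geq 2^d/3$ whenever $k\geq C_\Gamma\, d\ln(2d)$.
\end{enumerate}
\end{thm}

Thus the multidimensional form of the question in \cite{CCSW} has a positive answer on boxes and a negative answer on balls of dimension $d\geq3$, where the correct order is $k^{d-1}$. Parts (ii) and (iii) show that a $d^{\rm th}$ power of a logarithm must appear in Theorem~\ref{thm:Box}, and that no bound polynomial in both $k$ and $d$ is possible.

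We note three limitations. The exponents of the output in Theorem~\ref{thm:Box} are complex even when those of $f$ are purely imaginary. On the ball, the running time is polynomial in $1/\delta$. Finally, for the planar disk we only locate the sample complexity between $k$ and $k^{3/2}$.

Section~\ref{sec:setup} fixes notation and collects the tools we need. Section~\ref{sec:Alg} presents Algorithm~\ref{Alg1} and proves that filtered exponential sums are nearly sparse on the grid. Theorems~\ref{thm:Box} and~\ref{thm:Ball} are proven in \S\ref{sec:Error}, and Theorem~\ref{thm:Lower} in \S\ref{sec:Lower}. Open questions appear in \S\ref{sec:Conc}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Notation and Setup}
\label{sec:setup}

Let $\I:=[0,1]^d$ and $Q:=[-\frac12,\frac12]^d$, and let $\Ball$ be the unit ball. For an integer $J\geq2$ put $\I_J:=[2^{1-J},1-2^{1-J}]^d$. The standard basis vectors are $\mathbf e_1,\dots,\mathbf e_d$, and $\circ$ is the entrywise product. Unless stated otherwise, $C$ is an absolute constant whose value may change from line to line.

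An integer $A\geq1$, to be chosen in \S\ref{sec:Error}, determines both the filter and the frequency band:
\[
g(t):=e^{-A|t|^2},\qquad N:=\big\lceil e^{A/(20d)}\big\rceil,\qquad B:=\{n\in\Z^d:\|n\|_\infty\leq N\}.
\]
Note that $|B|\leq5^de^{A/20}$. For $\varphi\in L^2(Q)$ and $\xi\in\R^d$ we set
\[
\widehat\varphi(\xi):=\int_Q\varphi(t)e^{-2\pi i\xi\cdot t}\,dt,
\]
so that the values at $\xi\in\Z^d$ are the Fourier coefficients of $\varphi$. Let $\Sigma_s$ be the set of trigonometric polynomials $\sum_{n\in S}z_ne^{2\pi in\cdot t}$ with $S\subseteq B$ and $|S|\leq s$, and let
\[
\err_s(\varphi):=\min_{P\in\Sigma_s}\|\varphi-P\|_Q .
\]

\subsection{Shifted and Periodized Gaussians}

We will need Gaussians whose squares add up to almost exactly one, and each of which has decayed before it reaches the boundary of the window. Approximate partitions of unity by Gaussians of a single width are classical \cite{MS}. The first lemma is a multiscale version.

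\begin{lem}
\label{lem:Partition}
One can compute, in $\mathcal O(AJ)$ operations, at most $9AJ$ triples $(a,b,\omega)$ with
\[
b\in\{2^{-2},\dots,2^{-J}\},\qquad \tfrac b2\leq\min\{a,1-a\}\leq4b,\qquad 0\leq\omega\leq1,
\]
such that the sum $\sum\omega\, e^{-2A(t-a)^2/b^2}\one_{|t-a|\leq b/2}$ over all triples is at most $1+CJe^{-A/30}$ for $t\in\R$, and at least $1-CJe^{-A/30}$ for $t\in[2^{1-J},1-2^{1-J}]$.
\end{lem}

The second lemma replaces a Gaussian by a short exponential sum on an entire half-line. It is obtained by damping a periodized Gaussian.

\begin{lem}
\label{lem:ExpSum}
There is an explicit sum $E$ of $16A+1$ exponentials in one variable such that
\[
\big|E(\tau)-e^{-A\tau^2}\one_{|\tau|\leq1/2}\big|\leq Ce^{-A/4}\qquad\text{for all }\tau\geq-4 .
\]
\end{lem}

Both lemmas are proven in Appendix~\ref{app:Gauss}. A \emph{filter} $w$ is a choice of one triple $(a_i,b_i,\omega_i)$ for each coordinate, so the number $M$ of filters is at most $(9AJ)^d$. To each filter we attach
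\[
Q_w:=a+b\circ Q\subset\I,\qquad g_w(a+b\circ x):=g(x)\one_Q(x),\qquad \omega_w:=\prod_i\omega_i,\qquad E_w(t):=\prod_iE\Big(\pm\frac{t_i-a_i}{b_i}\Big).
\]
The sign is $+$ when $a_i\leq\frac12$ and $-$ otherwise, which makes every argument of $E$ at least $-4$ for $t\in\I$. Put $D:=\sum_w\omega_wg_w^2$ and $\gamma:=CdJe^{-A/30}$ with $C$ sufficiently large. If $\gamma\leq1$, then multiplying the one dimensional estimates gives
\begin{equation}
0\leq D\leq1+\gamma\ \text{ on }\I,\qquad |D-1|\leq\gamma\ \text{ on }\I_J,\qquad |E_w-g_w|\leq\gamma\ \text{ on }\I .
\label{equ:Frame}
\end{equation}

\subsection{A Trace Inequality for Exponential Sums}

We will use the Tur\'an--Nazarov inequality \cite{Na}. It states that if $v(\tau)=\sum_{j=1}^kc_je^{\mu_j\tau}$ with $c_j,\mu_j\in\C$, and $S$ is a subset of positive measure of an interval $I$, then
\begin{equation}
\sup_I|v|\leq e^{|I|\max_j|\operatorname{Re}\mu_j|}\Big(\frac{C|I|}{|S|}\Big)^{k-1}\sup_S|v| .
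\label{equ:Turan}
\end{equation}
For $d=1$, bounds like those in the next lemma are known as Nikolskii and Markov inequalities, and the passage to a half-line is a standard way of proving them (see \cite{Er}). The feature we need is that in several variables a bound of order $k^2$ holds for the sum over a whole orthonormal basis.

\begin{lem}
\label{lem:Trace}
Let $d\geq1$, and let $V$ be spanned by at most $k$ functions $e^{\lambda_j\cdot t}$ with $|\lambda_j|\leq F$ and $|\operatorname{Re}\lambda_j|\leq F_0$. If $\{\psi_j\}$ is an orthonormal basis of $V$ in $L^2(\I)$, then
\begin{equation}
\sum_j\int_{[0,1]^{d-1}}|\psi_j(\tau,t')|^2\,dt'\leq Ck(k+F_0)\qquad\text{for all }\tau\in[0,1].
\label{equ:Trace}
\end{equation}
Moreover, $\|\partial_1f\|_\I\leq Ck(k+F)\|f\|_\I$ for all $f\in V$. The same holds in every other coordinate.
\end{lem}

\begin{proof}
We may assume that $F_0\leq F$ and that the $\lambda_j$ are distinct. The left side of \eqref{equ:Trace} is the trace of the nonnegative form $q_\tau(f):=\int|f(\tau,t')|^2dt'$ with respect to $\|\cdot\|_\I^2$. Such a trace can only increase when the underlying norm is decreased, since matrix inversion reverses the order of positive definite matrices.

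Fix $f\in V$ and $t'$, and let $v:=f(\cdot,t')$. The set of $\tau\in[0,1]$ with $|v(\tau)|\leq\sqrt2\|v\|_{[0,1]}$ has measure at least $\frac12$. Hence \eqref{equ:Turan} gives $|v(\tau)|\leq\sqrt2e^{(F_0+Ck)\tau}\|v\|_{[0,1]}$ for $\tau\geq1$. With $\mu:=F_0+Ck+1$, integration over $t'$ yields
\[
\|f\|_\mu^2:=\int_0^\infty q_\tau(f)e^{-2\mu\tau}d\tau\leq2\|f\|_\I^2 .
\]
Integrating by parts, $q_0(f)=2\mu\|f\|_\mu^2-2\operatorname{Re}\langle\partial_1f,f\rangle_\mu$. The operator $\partial_1$ maps $V$ to itself, and its eigenvalues are the first coordinates $\lambda_{j,1}$. So the trace of $q_0$ with respect to $\|\cdot\|_\mu^2$ equals
\[
2\sum_j(\mu-\operatorname{Re}\lambda_{j,1})\leq2k(\mu+F_0).
\]
Its trace with respect to $\|\cdot\|^2_\I$ is at most twice this, which proves \eqref{equ:Trace} for $\tau=0$. For $\tau\leq\frac12$, apply this case, after rescaling, to the smaller box $[\tau,\tau+\frac12]\times[0,1]^{d-1}$. For $\tau>\frac12$, reflect.

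Now give $V$ the inner product of $L^2(\I)$. The operator $\partial_1+\partial_1^*$ on $V$ has the form $q_1-q_0$, so its Frobenius norm is at most $Ck(k+F_0)$. Choose an orthonormal basis in which $\partial_1$ is upper triangular. Its diagonal entries then have modulus at most $F$, and its entries above the diagonal agree with those of $\partial_1+\partial_1^*$. Thus $\|\partial_1\|\leq F+Ck(k+F_0)$.
\end{proof}

\subsection{A Noise Robust On-Grid SFT}

The following is the algorithm that we convert. It is assembled from the hashing and phase location techniques of \cite{GMS,HIKP}, and we claim no novelty for it. Because we need it for arbitrary $L^2$ inputs and with the constant $1+\varepsilon$, a proof is given in Appendix~\ref{app:SFT}.

\begin{thm}
\label{thm:SFT}
Let $s\in\mathbb N$ and $\varepsilon,\gamma,p\in(0,1]$. There is a nonadaptive randomized algorithm $\cA$ which, given sampling access to $\varphi\in L^2(Q)$, returns a trigonometric polynomial $P$ with $\mathcal O(s/\varepsilon^2)$ frequencies in $B$. With probability at least $1-p$,
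\[
\|P-P^*\|_Q\leq(1+\varepsilon)\|\varphi-P^*\|_Q+\gamma\|P^*\|_Q\qquad\text{for all }P^*\in\Sigma_s .
\]
It uses $s\varepsilon^{-4}\big(d\ln\frac{4sN}{\varepsilon\gamma p}\big)^{\mathcal O(1)}$ samples and operations.
\end{thm}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Description of the Proposed Approach}
\label{sec:Alg}

\begin{algorithm}
\SetKwInOut{Input}{Input}
\SetKwInOut{Output}{Output}
\Input{Sampling access to $u=f+\eta$ on $\I$, integers $A,J,s$, and $\varepsilon,p\in(0,\frac12]$}
\Output{An exponential sum $y$ approximating $f$}
Construct the $M$ filters from Lemmas~\ref{lem:Partition} and~\ref{lem:ExpSum}\\
\For{each filter $w$, with center $a$ and side lengths $b$}{
Run $\cA$ with parameters $s,\varepsilon,\gamma,p/M$ on the function $x\mapsto g(x)\,u(a+b\circ x)$, $x\in Q$\\
Let $P_w$ be its output, written as a function of $t=a+b\circ x\in\R^d$\\
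}
Return $y=\sum_w\omega_wE_wP_w$, expanded as a sum of exponentials
\caption{Converting an On-Grid SFT $\cA$ into an Off-Grid SFT}
\label{Alg1}
\end{algorithm}

Algorithm~\ref{Alg1} treats each filtered signal as a periodic function on its own box $Q_w$. If $\cA$ succeeds, then $P_w\approx g_wf$ on $Q_w$, and so $y\approx\sum_w\omega_wg_w^2f=Df\approx f$. In \cite{MZIC} the filter is undone by division on its passband. We apply the filter a second time and sum, which avoids amplifying the noise. At no point are the exponents $\lambda_j$ estimated.

For this to work, $g_wf$ must be close to an $s$-sparse trigonometric polynomial for a small $s$. The rest of this section proves that it is.

\subsection{The Sparsity of $gf$}

We work on $Q$. For $\xi,\xi'\in\R^d$ define
\begin{equation}
H(\xi,\xi'):=\Big(\frac{4A}{\pi}\Big)^{d/2}\int_{Q/2}\int_{Q/2}f(t+t')\,g(t)^2g(t')^2\,e^{-2\pi i(\xi\cdot t+\xi'\cdot t')}\,dt\,dt' ,
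\label{equ:Hankel}
\end{equation}
and put $\theta:=2^{d/2}e^{-A/16}$. As in Kronecker's classical theorem on Hankel matrices, the identity $f(t+t')=\sum_jc_je^{\lambda_j\cdot t}e^{\lambda_j\cdot t'}$ shows that the kernel $H$ has rank at most $k$, however large the $c_j$ are. Because $g$ is a Gaussian, $H$ is also nearly diagonal, with the spectrum of $gf$ on its diagonal.

\begin{lem}
\label{lem:Hankel}
For all $\xi,\xi'\in\R^d$,
\[
\Big|H(\xi,\xi')-e^{-\pi^2|\xi-\xi'|^2/(4A)}\;\widehat{gf}\Big(\frac{\xi+\xi'}2\Big)\Big|\leq\theta\|f\|_Q .
\]
\end{lem}

\begin{proof}
Substitute $t=\frac x2+v$ and $t'=\frac x2-v$, which has Jacobian one. The integrand in \eqref{equ:Hankel} becomes
\[
f(x)g(x)e^{-\pi i(\xi+\xi')\cdot x}\cdot e^{-4A|v|^2}e^{-2\pi i(\xi-\xi')\cdot v},
\]
and the domain becomes a subset of $Q\times\R^d$. Integrating over all of $Q\times\R^d$ gives exactly the stated main term. On the added region one of $t,t'$ lies outside $Q/2$, so that $|x|^2+4|v|^2=2|t|^2+2|t'|^2\geq\frac18$. There the integrand has modulus at most $|f(x)|e^{-A/16}e^{-2A|v|^2}$. The added region therefore contributes at most
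\[
\Big(\frac{4A}\pi\Big)^{d/2}e^{-A/16}\Big(\frac\pi{2A}\Big)^{d/2}\int_Q|f|\leq\theta\|f\|_Q .\qedhere
\]
\end{proof}

A nearly diagonal kernel of low rank has few large diagonal entries.

\begin{lem}
\label{lem:Count}
If $f\in\cE_k(F)$, then at most $k(2A+1)^d$ points $n\in\Z^d$ have $|\widehat{gf}(n)|>3k\theta\|f\|_Q$.
\end{lem}

\begin{proof}
Normalize so that $\|f\|_Q=1$, which gives $|\widehat{gf}|\leq1$ everywhere. If there were more such points, we could greedily choose $k+1$ of them, $n_0,\dots,n_k$, with $\|n_l-n_m\|_\infty>A$ for $l\neq m$. By Lemma~\ref{lem:Hankel}, the matrix $\big(H(n_l,n_m)\big)_{l,m}$ has off-diagonal entries of modulus at most $e^{-\pi^2A/4}+\theta\leq2\theta$. Its diagonal entries have modulus greater than $(3k-1)\theta\geq2k\theta$. It is thus strictly diagonally dominant and has rank $k+1$, a contradiction.
\end{proof}

Lemma~\ref{lem:Count} is all that the box requires. For the ball we need more. Near the sphere our boxes will be very thin, but each can be prolonged a long way toward the center. We model this by
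\[
Z_T:=Q+[0,T]\,\mathbf e_1,\qquad k_T:=\min\Big\{k,\frac{k^2}{1+T}\Big\},\qquad T\geq0 .
\]
The next lemma says that, relative to the energy of $f$ on $Z_T$, the function $gf$ behaves like a sum of only $k_T$ terms. Translation invariance is used in a related way by Ostrovskii \cite{Os}, who bounds the spectra of one dimensional reproducing filters.

\begin{lem}
\label{lem:Wiener}
If $f\in\cT_k(F)$ and $T\geq0$, then $\sum_{n\in\Z^d}|H(n,n)|\leq C(2A)^{d/2}\sqrt{k_T}\,\|f\|_{Z_T}$.
\end{lem}

\begin{proof}
Let $V$ be the span of the exponentials in $f$, and let $\{\psi_j\}$ be an orthonormal basis of $V$ in $L^2(Z')$, where $Z':=Q/2+[0,T]\mathbf e_1$. Map $Z'$ onto $\I$ by translating and rescaling each coordinate. This keeps the exponents purely imaginary, and it sends $Q/2$ to the slab $0\leq t_1\leq1/(2T+1)$. Integrating \eqref{equ:Trace} with $F_0=0$ over this slab, and also using $\dim V\leq k$, we get
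\begin{equation}
\sum_j\|\psi_j\|_{Q/2}^2\leq Ck_T .
\label{equ:SlabTrace}
\end{equation}

Since $V$ is translation invariant, we may write $f(t+t')=\sum_j\phi_j(t)\psi_j(t')$. For $t\in Q/2$ we have $t+Z'\subset Z_T$, and so $\sum_j|\phi_j(t)|^2=\|f(t+\cdot)\|^2_{Z'}\leq\|f\|_{Z_T}^2$. Consequently
\begin{equation}
\sum_j\|\phi_j\|_{Q/2}^2\leq\|f\|^2_{Z_T}.
\label{equ:Coeffs}
\end{equation}

Put $\Phi_j:=g^2\phi_j\one_{Q/2}$ and $\Psi_j:=g^2\psi_j\one_{Q/2}$. Then $H(n,n)=(4A/\pi)^{d/2}\sum_j\widehat{\Phi_j}(n)\widehat{\Psi_j}(n)$. The Cauchy--Schwarz inequality in $(j,n)$ and Parseval's identity give
\[
\sum_n|H(n,n)|\leq(2A)^{d/2}\Big(\sum_j\|\Phi_j\|_Q^2\Big)^{1/2}\Big(\sum_j\|\Psi_j\|_Q^2\Big)^{1/2}.
\]
As $g\leq1$, the claim follows from \eqref{equ:SlabTrace} and \eqref{equ:Coeffs}.
\end{proof}

We can now bound the best $s$-term error in both situations.

\begin{thm}
\label{thm:Sparse}
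Let $\beta:=C^d\big(k(k+F)+A\big)e^{-A/(40d)}$ with $C$ sufficiently large.
\begin{enumerate}
\item[(i)] If $f\in\cE_k(F)$ and $s\geq k(2A+1)^d$, then $\err_s(gf)\leq\beta\|f\|_Q$.
\item[(ii)] If $f\in\cT_k(F)$, $T\geq0$, and $s\geq1$, then
\[
\err_s(gf)\leq C(2A)^{d/2}\sqrt{k_T/s}\;\|f\|_{Z_T}+\beta\|f\|_Q .
\]
\end{enumerate}
\end{thm}

\begin{proof}
We first discard the frequencies outside $B$. Let $v$ be a smooth function on $[-\frac12,\frac12]$, not necessarily periodic. Integration by parts gives $|\widehat v(n)|\leq\|v'\|_{L^1}/(\pi|n|)$ for integers $n\neq0$, so $\sum_{|n|>N}|\widehat v(n)|^2\leq\|v'\|^2_{L^2}/N$. Apply this to $gf$ in each coordinate, with Parseval's identity in the others. Since $|\partial_ig|\leq A$ on $Q$, Lemma~\ref{lem:Trace} yields
\begin{equation}
\sum_{n\notin B}|\widehat{gf}(n)|^2\leq\frac dN\big(Ck(k+F)+A\big)^2\|f\|_Q^2\leq\frac{\beta^2}4\|f\|_Q^2 .
\label{equ:Tail}
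\end{equation}
We also have $3k\theta|B|^{1/2}\leq3k\,10^{d/2}e^{-3A/80}\leq\beta/2$.

For (i), keep the coefficients in $B$ which exceed $3k\theta\|f\|_Q$ in modulus. By Lemma~\ref{lem:Count} there are at most $s$ of them. The other coefficients in $B$ have $\ell^2$ norm at most $\frac\beta2\|f\|_Q$.

For (ii), keep the coefficients at the $s$ points $n\in B$ where $|H(n,n)|$ is largest. At every other point of $B$, $|H(n,n)|$ is at most $s^{-1}\sum_m|H(m,m)|$. These remaining values therefore have $\ell^2$ norm at most $s^{-1/2}\sum_m|H(m,m)|$, which Lemma~\ref{lem:Wiener} bounds. By Lemma~\ref{lem:Hankel}, replacing $H(n,n)$ with $\widehat{gf}(n)$ changes this norm by at most $\theta|B|^{1/2}\|f\|_Q\leq\frac\beta2\|f\|_Q$.

In both cases \eqref{equ:Tail} completes the proof.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Error Guarantees for Algorithm~\ref{Alg1} on Boxes and Balls}
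\label{sec:Error}

For each filter $w$, let $P_w^*$ be a best approximation to $g_wf$ in $L^2(Q_w)$ from $\Sigma_s$, transported to $Q_w$ by $t=a+b\circ x$. Put
\[
r:=\max_w\|g_wf-P_w^*\|_{Q_w},\qquad\zeta:=10M2^{Jd/2}\gamma .
\]
Note that $r\leq\|f\|_\I$. The change of variables multiplies all $L^2$ norms by the same factor, and it preserves $\cE_k(F)$ and $\cT_k(F)$ because every $b_i\leq1$. Theorems~\ref{thm:SFT} and~\ref{thm:Sparse} therefore apply on each $Q_w$ as stated.

\begin{lem}
\label{lem:Error}
Suppose that $\gamma\leq1$, and let
\[
\Delta:=(1+\varepsilon)\|\eta\|_\I+6\sqrt M\,r+\zeta\big(\|f\|_\I+\|\eta\|_\I\big).
\]
With probability at least $1-p$, the output of Algorithm~\ref{Alg1} satisfies both
\[
\|y-f\|_{\I_J}\leq\Delta\qquad\text{and}\qquad\|y-f\|_\I\leq\Delta+\|f\|_{\I\setminus\I_J}.
\]
\end{lem}

\begin{proof}
Assume that all $M$ calls to $\cA$ succeed, and put $\rho_w:=(P_w-g_wf)\one_{Q_w}$. Theorem~\ref{thm:SFT}, applied with $P_w^*$, gives
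\begin{equation}
\|\rho_w\|_\I\leq(1+\varepsilon)\big(\|g_w\eta\|_\I+r\big)+\gamma\big(\|f\|_\I+r\big)+r\leq(1+\varepsilon)\|g_w\eta\|_\I+4r+\gamma\|f\|_\I .
\label{equ:Local}
\end{equation}

Let $y_0:=\sum_w\omega_wg_wP_w$, so that $y_0-Df=\sum_w\omega_wg_w\rho_w$. By the Cauchy--Schwarz inequality, $|y_0-Df|^2\leq D\sum_w\omega_w|\rho_w|^2$ pointwise. Also $\sum_w\omega_w\|g_w\eta\|_\I^2=\int_\I D|\eta|^2$. Hence \eqref{equ:Frame}, \eqref{equ:Local}, and Minkowski's inequality give
\[
\|y_0-Df\|_\I\leq(1+\gamma)(1+\varepsilon)\|\eta\|_\I+\sqrt{2M}\big(4r+\gamma\|f\|_\I\big).
\]

Next, \eqref{equ:Local} implies that $\|P_w\|_{Q_w}\leq6(\|f\|_\I+\|\eta\|_\I)$. The cube $\I$ consists of $\prod_ib_i^{-1}\leq2^{Jd}$ full periods of $P_w$. So, by \eqref{equ:Frame},
\[
\|y-y_0\|_\I\leq\gamma\sum_w\|P_w\|_\I\leq6M2^{Jd/2}\gamma\big(\|f\|_\I+\|\eta\|_\I\big).
\]

Finally, $|Df-f|$ is at most $\gamma|f|$ on $\I_J$ and at most $|f|$ on the rest of $\I$. Adding the three estimates proves the lemma.
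\end{proof}

\subsection{Proof of Theorem~\ref{thm:Box}}

Any nonzero $f$ is a multiple of a member of some orthonormal basis of $V$. Applying \eqref{equ:Trace} near each of the $2d$ faces thus gives
\[
\|f\|^2_{\I\setminus\I_J}\leq Cd\,2^{-J}k(k+F)\|f\|_\I^2 .
\]
Take $J:=\lceil C_0L\rceil$, with an absolute constant $C_0$ so large that $\|f\|_{\I\setminus\I_J}\leq\frac\delta3\|f\|_\I$. Then run Algorithm~\ref{Alg1} with $\varepsilon/2$ in place of $\varepsilon$, and with
\[
A:=\lceil C_1d^2L\rceil,\qquad s:=k(2A+1)^d .
\]
Theorem~\ref{thm:Sparse}(i) gives $r\leq\beta\|f\|_\I$.

Each of $M$, $2^{Jd}$, $dJ$, $C^d(k(k+F)+A)$, $1/\varepsilon$, and $1/\delta$ has logarithm $\mathcal O(d(L+\ln C_1))$. On the other hand, $e^{-A/30}\leq e^{-A/(40d)}\leq e^{-C_1dL/40}$. A sufficiently large absolute constant $C_1$ therefore ensures that
\[
\gamma\leq1,\qquad6\sqrt M\beta\leq\delta/3,\qquad\zeta\leq\min\{\varepsilon/2,\delta/3\}.
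\]
The error bound now follows from Lemma~\ref{lem:Error}.

There are $M=(dL)^{\mathcal O(d)}$ calls to $\cA$. Since $\ln N$ and $\ln(1/\gamma)$ are $\mathcal O(A)$, each call costs $k\varepsilon^{-4}(dL)^{\mathcal O(d)}$ samples and operations. The output has $\mathcal O\big(M(16A+1)^ds/\varepsilon^2\big)$ terms, and each is computed in $\mathcal O(d)$ operations. \qed

\subsection{Proof of Theorem~\ref{thm:Ball}}

In this subsection all constants may depend on $d$. We cover the ball by boxes of thickness about $h$ and width about $\sqrt h$ at depth $h$, as in the economic cap coverings of convex geometry \cite{BL}. About $k^{d-1}$ boxes are needed for fixed $\delta$, so applying Theorem~\ref{thm:Box} to each of them would cost about $k^d$ samples. Theorem~\ref{thm:Sparse}(ii) is what saves the last factor of $k$.

For a box $R$, let $R^\circ$ be the concentric box with half the side lengths. Let $h_0\leq2^{-6}$ be a power of two, and let $h$ range over the powers of two in $[h_0,2^{-6}]$. Put $c:=1/(2\sqrt d)$. For each $h$, take a set $U_h$ of unit vectors which is a $c\sqrt h$-net of the sphere and has $\mathcal O(1)$ points in every cap of radius $2\sqrt h$. The radial projection of a grid on the surface of a cube will do, and $|U_h|=\mathcal O(h^{-(d-1)/2})$. Complete each $v\in U_h$ to an orthonormal basis $v,v_2,\dots,v_d$, and define
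\begin{align*}
R&:=\{t:\ h\leq1-t\cdot v\leq9h,\quad|t\cdot v_i|\leq2c\sqrt h\ \text{ for }i\geq2\},\\
Z(R)&:=\{t:\ h\leq1-t\cdot v\leq\tfrac12,\quad\ |t\cdot v_i|\leq2c\sqrt h\ \text{ for }i\geq2\}.
\end{align*}
We say that $R$ has \emph{level} $h$. In addition, choose $\mathcal O(1)$ cubes $R\subset\Ball$, of side at most one, such that the $R^\circ$ cover $\{|t|\leq\frac{29}{32}\}$. These cubes are given level $h=1$ and $Z(R):=R$.

\begin{lem}
\label{lem:Cover}
The sets $R^\circ$ cover $\{|t|\leq1-3h_0\}$, and $R\subset Z(R)\subset\Ball$. Every point lies in $\mathcal O(1)$ of the boxes $R$, and in $\mathcal O(1)$ of the sets $Z(R)$ of any one level.
\end{lem}

\begin{proof}
Only the levels $h\leq2^{-6}$ need checking. If $\frac{29}{32}\leq|t|\leq1-3h_0$, choose $h$ with $3h\leq1-|t|\leq6h$, and choose $v\in U_h$ within $c\sqrt h$ of $t/|t|$. Then $3h\leq1-t\cdot v\leq6h+c^2h/2\leq7h$ and $|t\cdot v_i|\leq c\sqrt h$, so $t\in R^\circ$.

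If $t\in Z(R)$, its component orthogonal to $v$ has length at most $\sqrt h$. Hence $|t|^2\leq(1-h)^2+h\leq1-h/2$. Since $t\cdot v\geq\frac12$, the vector $v$ lies within $2\sqrt h$ of $t/|t|$, which leaves $\mathcal O(1)$ choices of $v$ at level $h$. If moreover $t\in R$, then $h/4\leq1-|t|\leq9h$, which leaves $\mathcal O(1)$ choices of $h$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Ball}(i)]
On each radial segment $\frac12\leq|t|\leq1$, the function $f$ is a sum of at most $k$ exponentials with imaginary exponents. Lemma~\ref{lem:Trace} with $d=1$ and $F_0=0$, integrated in polar coordinates, gives
\[
\|f\|^2_{\{1-3h_0<|t|\leq1\}}\leq Ck^2h_0\|f\|_\Ball^2 .
\]
Choose $h_0$ of order $\delta^2/k^2$, so that the right side is at most $\frac{\delta^2}2\|f\|_\Ball^2$. The number of levels is then $\ell=\mathcal O(L)$.

Identify each box $R$ with $\I$ by an affine map, with the first coordinate increasing in the direction $-v$. All sides of $R$ are at most one, so $\cT_k(F)$ is preserved. On a box of level $h$, run Algorithm~\ref{Alg1} with $J=3$, $\varepsilon=\frac12$, $A=\lceil C_1L\rceil$, and
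\[
s=s_h:=\big\lceil C_2\,M(2A)^d\,\ell\,\delta^{-2}\min\{k,k^2h\}\big\rceil .
\]
Divide the failure probability $p$ equally among the boxes, and call the outputs $y_R$. Note that $\I_3$ corresponds to $R^\circ$. Set $y(t):=y_R(t)$ for the first $R$, in some fixed order, with $t\in R^\circ$. Set $y(t):=0$ if there is no such $R$.

Consider a box of level $h\leq2^{-6}$. Each of its $Q_w$ has thickness at most $2h$ in the direction $v$. Prolonging $Q_w$ inward by $T:=1/(8h)$ times its thickness therefore stays inside $Z(R)$, because $9h+\frac14\leq\frac12$. For this $T$ we have $k_T\leq8\min\{k,k^2h\}$. At level $h=1$ the same two facts hold with $T=0$. By Theorem~\ref{thm:Sparse}(ii), the quantity $r=r_R$ for the box $R$ thus satisfies
\[
Mr_R^2\leq C\Big(\frac{\delta^2}{C_2\ell}+M\beta^2\Big)\|f\|^2_{Z(R)} .
\]
Square the first bound of Lemma~\ref{lem:Error} and sum over $R$, using Lemma~\ref{lem:Cover}. Provided that $\zeta\leq1$, this gives
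\[
\sum_R\|y_R-f\|^2_{R^\circ}\leq C\|\eta\|_\Ball^2+C\Big(\frac{\delta^2}{C_2}+\ell M\beta^2+\zeta^2\Big)\|f\|_\Ball^2 .
\]
As in the proof of Theorem~\ref{thm:Box}, sufficiently large $C_1$ and $C_2$ make $\gamma\leq\zeta\leq1$ and make the coefficient of $\|f\|^2_\Ball$ at most $\delta^2/2$. Adding the outer shell yields $\|y-f\|^2_\Ball\leq C\|\eta\|_\Ball^2+\delta^2\|f\|^2_\Ball$, which implies \eqref{equ:Goal}.

Up to a factor $\mathcal O(L^{\mathcal O(d)})$, the number of samples and operations is
\[
\sum_hh^{-(d-1)/2}\big(1+\delta^{-2}\min\{k,k^2h\}\big).
\]
For $d\geq3$, each term is at most $h_0^{-(d-1)/2}+\delta^{-2}k^2h_0^{-(d-3)/2}=\mathcal O\big((k/\delta)^{d-1}\big)$. For $d=2$, use $\min\{k,k^2h\}\leq k^{3/2}h^{1/2}$ to bound each term by $\mathcal O(k^{3/2}\delta^{-2})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Ball}(ii)]
All norms here are taken on $\Ball$. Start from $f_0:=0$. Given $f_m\in\cT_k(F)$, apply part (i) to $u-f_m$ with sparsity $2k$, precision $\frac1{10}$, and fresh randomness. This produces $y$ with
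\[
\|f_m+y-f\|\leq\Delta_m:=C\|\eta\|+\tfrac1{10}\|f-f_m\| .
\]
Choose $f_{m+1}\in\cT_k(F)$ whose distance to $f_m+y$ exceeds the infimum over $\cT_k(F)$ by at most $\|y\|/10$. (If $y=0$, take $f_{m+1}=f_m$.) This step uses no samples. The infimum is at most $\Delta_m$, and $\|y\|\leq\Delta_m+\|f-f_m\|$. Hence
\[
\|f_{m+1}-f\|\leq2\Delta_m+\tfrac1{10}\big(\Delta_m+\|f-f_m\|\big)\leq3C\|\eta\|+\tfrac12\|f-f_m\| .
\]
After $\lceil\log_2(1/\delta)\rceil$ rounds, among which $p$ is divided equally, the error is at most $6C\|\eta\|+\delta\|f\|$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Lower Bounds}
\label{sec:Lower}

Each part of Theorem~\ref{thm:Lower} comes from a large family of signals concentrated on disjoint sets. The noise erases such a signal outside its set, so the algorithm has to find the set by sampling.

\begin{lem}
\label{lem:Needle}
Let $S_1,\dots,S_K\subset\Omega$ be disjoint measurable sets. Suppose that the class contains nonzero $f_1,\dots,f_K$ with $\|f_l\|_{\Omega\setminus S_l}\leq\|f_l\|_\Omega/(4\Gamma)$. Then every algorithm as in Theorem~\ref{thm:Lower} has $q\geq K/3$.
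\end{lem}

\begin{proof}
On the input $f=\eta=0$, the algorithm returns $0$ with probability at least $\frac23$. On that same input, some $S_l$ is sampled with probability at most $q/K$. Now take $f=f_l$ and $\eta=-f_l\one_{\Omega\setminus S_l}$, so that $u$ vanishes outside $S_l$. With the same random choices, the two executions agree unless $S_l$ is sampled. The output is therefore $0$ with probability at least $\frac23-q/K$. This output violates \eqref{equ:Goal}, since $\Gamma\|\eta\|_\Omega+\delta\|f_l\|_\Omega\leq\frac34\|f_l\|_\Omega$. Hence $\frac23-q/K\leq\frac13$.
\end{proof}

We also use the familiar fact that polynomials are limits of Fourier-sparse signals \cite{CKPS}. If $P$ is a polynomial in one variable of degree less than $k$, and $v\in\R^d$, then
\begin{equation}
P\Big(\frac{e^{i\nu v\cdot t}-1}{i\nu}\Big)\longrightarrow P(v\cdot t)\quad\text{uniformly on }\Omega\text{ as }\nu\to0 .
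\label{equ:Limit}
\end{equation}
For small $\nu$ the left side belongs to $\cT_k(1)$.

\begin{proof}[Proof of Theorem~\ref{thm:Lower}]
In parts (i) and (ii), implied constants may depend on $d$, and $\rho$ is a large integer depending only on $d$ and $\Gamma$.

(i) Put $m:=\lfloor k/d\rfloor$, and define a polynomial $P$ of degree $d(m-1)<k$ by
\[
P(\cos\alpha):=\Big(\frac{\sin(m\alpha/2)}{m\sin(\alpha/2)}\Big)^{2d}.
\]
It is bounded below by a positive constant for $0\leq\alpha\leq1/m$, and above by $(\pi/(m\alpha))^{2d}$ for $0<\alpha\leq\pi$. For a unit vector $v$, Lebesgue measure on $\Ball$ induces a multiple of $\sin^d\alpha\,d\alpha$ under $v\cdot t=\cos\alpha$. So the squared norm of $P(v\cdot t)$ on $\Ball$ is at least a constant times $m^{-d-1}$. Its squared norm outside the cap $S_v:=\{t\in\Ball:v\cdot t>\cos(\rho/m)\}$ is
\[
\mathcal O\Big(\int_{\rho/m}^\infty(m\alpha)^{-4d}\alpha^d\,d\alpha\Big)=\mathcal O\big(\rho^{1-3d}m^{-d-1}\big).
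\]
For large $\rho$, \eqref{equ:Limit} therefore supplies a member of $\cT_k(1)$ concentrated on $S_v$ in the sense of Lemma~\ref{lem:Needle}.

Take $k$ so large that $\rho/m<1$. If the angle between $v$ and $v'$ is at least $2\rho/m$, then $|v+v'|\leq2\cos(\rho/m)$, and so $S_v$ and $S_{v'}$ are disjoint. The sphere contains at least a constant times $(m/\rho)^{d-1}$ directions separated in this way, which proves (i).

(ii) Let $\langle\tau\rangle$ be the distance from $\tau$ to $\Z$, and let $W(\tau):=\sum_{l=0}^{k-1}e^{2\pi il\tau}$. Then $|W|^2$ has integral $k$ over a period, and $|W(\tau)|\leq1/(2\langle\tau\rangle)$. So on each period, all but a fraction $\mathcal O(1/\rho)$ of its integral comes from $\langle\tau\rangle\leq\rho/k$. Let $\tau_0$ range over a progression of step $3\rho/k$ in $[\frac14,\frac34]$. The functions $W(t_1-\tau_0)$ give the bound for $\cT_k(F)$.

For $\cE_k(F)$, let each of $a_1,\dots,a_d$ range over the numbers $\rho^2,\rho^4,\dots$ not exceeding $F/(8dk)$. Consider
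\[
e^{-a\cdot t}\,W(a_1t_1-\tau_0)\in\cE_k(F),\qquad S_{a,\tau_0}:=\Big\{t:\ \frac1\rho<a_it_i\leq\rho\ \text{ for all }i,\quad\langle a_1t_1-\tau_0\rangle\leq\frac\rho k\Big\}.
\]
These sets are disjoint subsets of $\I$, and there are at least $c\,k\ln^dF$ of them when $F\geq k^2$ and $k$ is large.

The squared modulus of each function is a product over the coordinates. For $i\geq2$, the factor $e^{-2a_it_i}$ has a fraction $\mathcal O(1/\rho)$ of its integral outside $1/\rho<a_it_i\leq\rho$. In the first coordinate, $e^{-2a_1t_1}$ varies by a factor $e^2$ on each period of $W$. The condition $\langle a_1t_1-\tau_0\rangle\leq\rho/k$ thus discards a fraction $\mathcal O(1/\rho)$, and it implies $a_1t_1>1/\rho$ once $k\geq8\rho>64$. The condition $a_1t_1\leq\rho$ discards a fraction $\mathcal O(e^{-2\rho})$. Lemma~\ref{lem:Needle} now applies.

(iii) Let $a:=\ln(64\Gamma^2d)$. For $v\in\{\pm1\}^d$ put $\tau_v(t):=a\sum_iv_i(t_i-\frac12)$, and let $S_v:=\{t\in\I:v_i(t_i-\frac12)>0\text{ for all }i\}$. These $2^d$ sets are disjoint. Jensen's inequality gives $\|e^{\tau_v}\|_\I\geq1$, and integrating one coordinate at a time gives
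\[
\|e^{\tau_v}\|^2_{\I\setminus S_v}\leq de^{-a}\|e^{\tau_v}\|^2_\I=(8\Gamma)^{-2}\|e^{\tau_v}\|_\I^2 .
\]
Since $|\tau_v|\leq ad/2$, replacing $e^{\tau_v}$ by its Taylor polynomial of degree $k-1$ in $\tau_v$ changes it by at most $e^{ad/2}(ead/(2k))^k$. This is less than $1/(100\Gamma)$ when $k\geq C_\Gamma d\ln(2d)$. Now apply \eqref{equ:Limit} and Lemma~\ref{lem:Needle}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Conclusion}
\label{sec:Conc}

Gaussian filters convert a noise robust on-grid SFT into an algorithm for exponential sums in several variables, with no assumption on the spacing of their exponents. For fixed $d$, the resulting sample complexities are optimal up to logarithmic factors: $k$ on a box, and $k^{d-1}$ on a ball of dimension $d\geq3$. The results are theoretical, and we have neither optimized the logarithmic factors nor tested the algorithms numerically.

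Three questions remain open. The first is the correct exponent for the disk, which lies in $[1,\frac32]$. The second is whether the sample bound of Theorem~\ref{thm:Ball}(ii) can be attained with a comparable running time. The third is whether, for $f\in\cT_k(F)$ and $d\geq2$, the output of Theorem~\ref{thm:Box} can be made to have purely imaginary exponents at nearly linear cost.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\appendix

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proofs of Lemmas~\ref{lem:Partition} and~\ref{lem:ExpSum}}
\label{app:Gauss}

\begin{proof}[Proof of Lemma~\ref{lem:Partition}]
Let $G_\sigma$ be the centered normal density with standard deviation $\sigma$. For $j\geq1$, let $\chi_j$ be the indicator function of $[2^{-j},1-2^{-j}]$, and put $S_j:=G_{2^{-j}/\sqrt A}*\chi_j$. Then $S_1=0$ and $0\leq S_J\leq1$. Also $S_J\geq1-2e^{-A/2}$ on $[2^{1-J},1-2^{1-J}]$. It therefore suffices to approximate each $S_j-S_{j-1}$, $2\leq j\leq J$, uniformly to within $Ce^{-A/30}$ using at most $9A$ triples.

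Fix $j$, and put $b:=2^{-j}$ and $\sigma:=b/\sqrt A$. Variances add under convolution, so
\[
S_j-S_{j-1}=G_{\sigma/2}*\rho,\qquad\text{where}\quad\rho:=G_{\sqrt3\sigma/2}*\chi_j-G_{\sqrt{15}\sigma/2}*\chi_{j-1}.
\]
We discretize this convolution on the grid $\Lambda:=(b/A)\Z$. Poisson summation gives
\begin{equation}
\frac bA\sum_{a\in\Lambda}G_{\sigma'}(a-x)=1+\mathcal O(e^{-A})\qquad\text{for all }x\in\R\text{ and }\sigma'\geq\sigma/\sqrt8 .
\label{equ:Poisson}
\end{equation}
For $\sigma_1\geq\sigma/2$, completing the square shows that
\[
G_{\sigma/2}(t-a)\,G_{\sigma_1}(a-t')=(G_{\sigma/2}*G_{\sigma_1})(t-t')\cdot G_{\sigma'}(a-x)
\]
for some $\sigma'\geq\sigma/\sqrt8$ and some $x$, neither depending on $a$. Sum over $a\in\Lambda$, and integrate against $\chi_j(t')$ or $\chi_{j-1}(t')$. The result is
\begin{equation}
S_j(t)-S_{j-1}(t)=\frac bA\sum_{a\in\Lambda}\rho(a)G_{\sigma/2}(t-a)+\mathcal O(e^{-A}).
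\label{equ:Discrete}
\end{equation}

Both terms in the definition of $\rho$ lie in $[0,1]$. Each of its two Gaussians has mass at most $\nu:=2e^{-A/30}$ outside $[-b/2,b/2]$. Write $\bar a:=\min\{a,1-a\}$. The first term is at least $1-\nu$ when $\bar a\geq3b/2$, and the second is at most $\nu$ when $\bar a\leq3b/2$. Thus $\rho\geq-\nu$ everywhere. Furthermore, both terms are at most $\nu$ when $\bar a<b/2$, and both are at least $1-\nu$ when $\bar a>4b$. In these two cases $|\rho(a)|\leq\nu$.

We may therefore replace $\rho(a)$ in \eqref{equ:Discrete} by $\max\{\rho(a),0\}$ when $b/2\leq\bar a\leq4b$, and by $0$ otherwise. By \eqref{equ:Poisson}, this changes the sum by $\mathcal O(\nu)$. At most $7A+2\leq9A$ terms remain. They have the form $\omega e^{-2A(t-a)^2/b^2}$ with
\[
\omega:=\sqrt{\frac2{\pi A}}\,\max\{\rho(a),0\}\in[0,1].
\]
Restricting each term to $|t-a|\leq b/2$ costs a further $9Ae^{-A/2}=\mathcal O(e^{-A/30})$.
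\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:ExpSum}]
Completing the square and applying Poisson summation gives
\begin{align*}
\sum_{m\in\Z}e^{-8Am}e^{-A(\tau-8m)^2}&=e^{A/4-A\tau}\sum_{m\in\Z}e^{-A(\tau-\frac12-8m)^2}\\
&=\frac{e^{A/4-A\tau}}8\sqrt{\frac\pi A}\,\sum_{n\in\Z}e^{-\pi^2n^2/(64A)}\,e^{\pi in(\tau-\frac12)/4}.
\end{align*}
Let $E(\tau)$ be the last expression with the sum restricted to $|n|\leq8A$. For $\tau\geq-4$, the omitted terms contribute at most $Ce^{17A/4-\pi^2A}\leq Ce^{-5A}$.

In the first sum, the term $m=0$ is $e^{-A\tau^2}$. Every other term is at most $e^{-8A|m|}$. This is clear for $m>0$, and for $m<0$ it follows from $\tau-8m\geq4|m|$. Finally, $e^{-A\tau^2}\leq e^{-A/4}$ when $|\tau|>\frac12$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem~\ref{thm:SFT}}
\label{app:SFT}

Functions on $Q$ are extended periodically, and all norms are taken on $Q$. We write $\mathrm e(x):=e^{2\pi ix}$, and $\langle x\rangle$ again denotes the distance from $x$ to $\Z$. The first step is to estimate all coefficients in $B$ uniformly.

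\begin{lem}
\label{lem:Uniform}
Given $K\geq1$ and sampling access to $\varphi\in L^2(Q)$, one can compute the nonzero entries of a vector $z\in\C^B$ such that $\max_{n\in B}|z_n-\widehat\varphi(n)|\leq\|\varphi\|/\sqrt K$ with probability at least $1-p$. This takes $K\big(d\ln\frac{4KN}p\big)^{\mathcal O(1)}$ samples and operations. The sample points do not depend on $\varphi$, and they form arithmetic progressions of length at least $K$.
\end{lem}

\begin{proof}
Put $\nu:=\|\varphi\|/\sqrt K$ and $\ell:=\lceil\log_2(2N+1)\rceil$. Let $Y:=\{0\}\cup\{2^{-l}\mathbf e_i:1\leq l\leq\ell,\ 1\leq i\leq d\}$, and let $m$ be the least power of two exceeding $4000|Y|K$. Define $W(x):=\frac1m\sum_{j=0}^{m-1}\mathrm e(jx)$.

In one \emph{trial} we draw $\alpha,\sigma\in Q$ independently and uniformly. Using the FFT we then compute, for all $v\in Y$ and $0\leq b<m$,
\[
U_b(v):=\frac1m\sum_{j=0}^{m-1}\varphi(\alpha+v+j\sigma)\,\mathrm e(-jb/m)=\sum_{n\in\Z^d}\widehat\varphi(n)\,\mathrm e\big(n\cdot(\alpha+v)\big)\,W\Big(n\cdot\sigma-\frac bm\Big).
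\]
The series converges in $L^2(d\alpha)$.

Fix $n\in B$, and let $b(n)$ satisfy $\langle n\cdot\sigma-b(n)/m\rangle\leq1/(2m)$. The factor $W$ in the $n^{\rm th}$ term of $U_{b(n)}(v)$ then has modulus at least $2/\pi$. For $n'\neq n$, the corresponding factor has modulus at most $\min\{1,(m\langle(n'-n)\cdot\sigma\rangle)^{-1}\}$. Since $(n'-n)\cdot\sigma$ is uniform modulo one, the mean square of this bound is at most $4/m$. By Parseval's identity in $\alpha$, the sum of all terms with $n'\neq n$ has mean square at most $4\|\varphi\|^2/m$. Call the trial \emph{good for} $n$ if this sum has modulus at most $\nu/10$ for every $v\in Y$. By Markov's inequality, this happens with probability at least $\frac9{10}$.

In a good trial, dividing $U_{b(n)}(0)$ by $\mathrm e(n\cdot\alpha)W(n\cdot\sigma-b(n)/m)$ estimates $\widehat\varphi(n)$ to within $\pi\nu/20$. Suppose in addition that $|\widehat\varphi(n)|>\nu$. Then the argument of $U_{b(n)}(2^{-l}\mathbf e_i)/U_{b(n)}(0)$ is within $2\arcsin(\pi/20)<\pi/2$ of $2\pi n_i/2^l$. Taken for $l=1,\dots,\ell$ in order, these arguments determine the binary digits of $n_i\bmod2^\ell$, and hence $n$. We apply this decoding to every $b$ and record each result that lies in $B$ as a candidate.

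Run $\mathcal O(\ln(2|B|/p))$ independent trials. By Hoeffding's inequality and a union bound, with probability at least $1-p$ a strict majority of them are good for each $n\in B$. For a candidate $n$, let $z_n$ be the median of its estimates, with real and imaginary parts treated separately. Its error is at most $\sqrt2\pi\nu/20\leq\nu$. Every other $n\in B$ has $|\widehat\varphi(n)|\leq\nu$, and we set $z_n:=0$. Each trial yields at most $m$ candidates, so the cost is as stated.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:SFT}]
Put $\varepsilon':=\varepsilon/10$, $K:=s+\lceil s/\varepsilon'^2\rceil$, and $P_0:=0$. Given $P_j$, apply Lemma~\ref{lem:Uniform} to $\varphi-P_j$ with parameter $K/\varepsilon'^2$ and fresh randomness, and add the coefficients of $P_j$ to the result. This gives a vector $z$ with
\[
\max_{n\in B}|z_n-\widehat\varphi(n)|\leq\nu:=\varepsilon'\|\varphi-P_j\|/\sqrt K .
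\]
Let $S$ index the $K$ entries of $z$ of largest modulus, or let $S=B$ if $|B|\leq K$. Define $P_{j+1}(t):=\sum_{n\in S}z_n\mathrm e(n\cdot t)$.

Take any $P^*\in\Sigma_s$, with frequency set $S^*$, and put $\rho:=\|\varphi-P^*\|$. The coefficients of $P_{j+1}-P^*$ vanish outside $S\cup S^*$. They differ from those of $\varphi-P^*$ by at most $\nu$ on $S$, and by $-\widehat\varphi(n)$ on $S^*\setminus S$.

If $S^*\setminus S$ is nonempty, then $S\setminus S^*$ has at least $K-s$ elements. One of them, $n'$, has $|\widehat\varphi(n')|\leq\rho/\sqrt{K-s}$. Every $n\in S^*\setminus S$ has $|z_n|\leq|z_{n'}|$, and so $|\widehat\varphi(n)|\leq\rho/\sqrt{K-s}+2\nu$. Therefore
\[
\|P_{j+1}-P^*\|\leq\rho+\nu\sqrt K+\varepsilon'\rho+2\nu\sqrt s\leq(1+4\varepsilon')\rho+3\varepsilon'\|P_j-P^*\| ,
\]
where the last step uses $\|\varphi-P_j\|\leq\rho+\|P_j-P^*\|$. Since $(1+4\varepsilon')/(1-3\varepsilon')\leq1+\varepsilon$, induction gives
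\[
\|P_j-P^*\|\leq(1+\varepsilon)\rho+2^{-j}\|P^*\| .
\]
We stop after $\lceil\log_2(2/\gamma)\rceil$ rounds, and divide $p$ equally among them.

It remains to account for evaluating $P_j$ along an arithmetic progression of length $m\geq K$. These values are the first $m$ Taylor coefficients of a sum of at most $K$ fractions of the form $c/(1-\xi X)$. Adding the fractions along a binary tree and performing one power series division takes $\mathcal O(m\log^2m)$ operations \cite{GG}. The stated cost follows, because $K/\varepsilon'^2=\mathcal O(s\varepsilon^{-4})$.
\end{proof}

\end{document}
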